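\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,array}
\usepackage[margin=2.6cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theoremone}{Theorem 1}
\newtheorem*{theoremtwo}{Theorem 2}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cF}{\mathcal{F}}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
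\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}

\title{On Fano threefolds with everywhere good reduction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study smooth projective schemes over $\Z$ whose fibres are Fano threefolds. We construct infinitely many of Picard rank one and genus $12$ which are pairwise non-isomorphic over $\CC$. Hence Shafarevich finiteness fails for prime Fano threefolds over every number field, even if no place of bad reduction is allowed. We also settle existence and geometric finiteness over $\Z$ for each of the $105$ deformation families of Fano threefolds. A family has a member over $\Z$ if and only if $h^{1,2}=0$ and the Picard rank is at most $6$. Exactly ten of these $55$ families contain infinitely many complex threefolds with a Fano model over $\Z$.
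\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

\subsection*{Background: two questions of Shafarevich.}
In 1962 Shafarevich asked whether a curve of positive genus over $\Q$ can have good reduction at every prime. He also asked whether the curves of a given genus $g\geq2$ over a number field, with good reduction outside a given finite set of places, are finite in number. The first question was answered negatively by Abrashkin and Fontaine (\cite{Abr90}, \cite{Fon85}), and the second positively by Faltings. Both make sense for any bounded class of varieties. Few smooth projective schemes over $\Z$ are known; see the introductions of \cite{Sch23} and \cite{BMP26}.

For del Pezzo surfaces, finiteness is a theorem of Scholl (\cite{Sch85}), and the models over $\Z$ are classified in \cite{BMP26}. Fano threefolds are the next case. Javanpeykar and Loughran (\cite{JL18}) proved finiteness for several of their families. They also gave a counterexample of Picard rank two, by blowing up lines on an intersection of two quadrics. These threefolds have $h^{1,2}\neq0$, so they have no model over $\Z$.

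The closest earlier work is that of Ito, Kanemitsu, Takamatsu and Tanaka, on Mukai varieties of genus $7$ (\cite{IKTT24}), on quintic del Pezzo threefolds (\cite{IKTT25}) and on prime Fano threefolds of genus $12$ (\cite{IKTT26}). In particular, they showed that the last two families have a member over $\Z$. In genus $12$ they treated the finiteness question for threefolds with an automorphism group of positive dimension; it fails for the type $\mathbb{G}_a$, which consists of the forms of one complex threefold. Our first result gives infinitely many different complex threefolds, with no bad prime at all.

\begin{theoremone}[Propositions \ref{prop:v22smooth} and \ref{prop:v22moduli}]
Let $a_0,a_1,a_2,b_0,b_1,b_2,b_3$ be the coordinates on $\Z^7$. For $m\in\Z$, let $X_m\subset\Gr(3,7)_\Z$ be the scheme of $3$-planes which are isotropic for the three alternating forms
\[
\sum_{i=0}^2a_i\wedge b_i,\qquad \sum_{i=0}^2a_i\wedge b_{i+1},\qquad
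b_1\wedge b_2+a_0\wedge b_3+(a_1+a_2)\wedge b_0+m\,a_1\wedge a_2 .
\]
Then $X_m$ is smooth over $\Z$, and its fibres are prime Fano threefolds of genus $12$. Any complex threefold is isomorphic to $(X_m)_\CC$ for at most finitely many $m$.
\end{theoremone}

The description of these threefolds by nets of alternating forms is due to Mukai (\cite{Muk92}). What we need is a test for smoothness which can be applied in all characteristics at once. We show that it is enough for the net to have constant rank and for one quadric in $\PP^{20}$ to be smooth. We then tell the $X_m$ apart by the plane quartic which Mukai and Schreyer (\cite{Muk92}, \cite{Sch01}) attach to a net.

\subsection*{The other deformation families.}
Complex Fano threefolds form $105$ deformation families, by the work of Iskovskikh and of Mori and Mukai (\cite{IP99}, \cite{MM81}). We answer both questions over $\Z$ for each of them, counting threefolds up to isomorphism over $\CC$.

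\begin{theoremtwo}[Theorem \ref{thm:main}]
A deformation family contains the complex fibre of a Fano threefold over $\Z$ if and only if its members have $h^{1,2}=0$ and Picard rank at most $6$. It contains infinitely many non-isomorphic such fibres if and only if it is one of the ten families
\[
\text{\rm 1-10,\ 2-20,\ 2-21,\ 2-22,\ 2-24,\ 3-5,\ 3-8,\ 3-10,\ 3-12,\ 4-13}.
\]
\end{theoremtwo}

The condition $h^{1,2}=0$ is the one imposed by the theorem of Abrashkin and Fontaine. The only further obstruction is that the plane over $\F_2$ has too few points. Among the $55$ families which pass both tests, eleven have infinitely many complex members. One of the eleven, the family 3-13, has exactly two members with a Fano model over $\Z$.

\subsection*{Organisation of the paper}
In Section \ref{sec:prelim} we state the two theorems on which the negative results rest. We then prove a criterion for a blow-up to be Fano and a criterion for the smoothness of Mukai's model, both valid in every characteristic.

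Section \ref{sec:main} begins with the statement of the main result. Its proof has four steps:
\begin{itemize}
\item the threefolds of genus $12$ (Subsection \ref{ssec:v22});
\item the construction of a member over $\Z$ in each of the other $54$ families (Subsection \ref{ssec:constr});
\item the variation of moduli in nine of these constructions (Subsection \ref{ssec:infinite});
\item the obstructions in Picard rank at least $7$ and in the family 3-13 (Subsection \ref{ssec:obstr}).
\end{itemize}
Section \ref{sec:cons} gives consequences for other base rings, for higher dimensions and for a weaker notion of good reduction.

\subsection*{Notations}
The letter $k$ denotes an algebraically closed field of any characteristic, and $m$ denotes an integer. The Picard rank is written $\rho$. The families are numbered as in \cite{ACC23}; the first number is $\rho$. We write $H$ for the hyperplane class and $H_i$ for the hyperplane class of the $i$-th factor of a product, and we omit pull-backs from the notation. The Grassmannian $\Gr(r,n)$ parametrizes subspaces, and $\cU$ is its tautological subbundle.

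\section{Integral models, blow-ups and nets of alternating forms}\label{sec:prelim}

\subsection{Fano threefolds over the integers}

\begin{definition}
A \emph{Fano threefold over $\Z$} is a smooth projective morphism $X\to\Spec\Z$, with geometrically connected fibres of dimension $3$, such that $-K_X$ is ample on every fibre. For a deformation family $\cF$ of complex Fano threefolds, $\cF(\Z)$ denotes the set of isomorphism classes of those members of $\cF$ which are of the form $X_\CC$ for such an $X$.
\end{definition}

\begin{theorem}[\cite{Abr90}, \cite{Fon93}]\label{thm:AF}
If $X$ is smooth and proper over $\Z$, then $h^{i,j}(X_\CC)=0$ whenever $i\neq j$ and $i+j\leq3$.
\end{theorem}

Let $W=\{x\cdot y=0\}\subset\PP^2\times\PP^2$ be the flag threefold. Tanaka has extended the Mori--Mukai classification to positive characteristic. We use two cases of it.

\begin{theorem}[\cite{MM81}, \cite{Tan23}]\label{thm:tanaka}
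Let $X$ be a smooth Fano threefold over $k$.
\begin{enumerate}
\item If $\rho(X)\geq6$, then $X$ is the product of $\PP^1$ and a del Pezzo surface.
\item If $\rho(X)=3$ and $(-K_X)^3=30$, then $X$ is the blow-up of $W$ along a smooth curve of bidegree $(2,2)$ which both projections embed in $\PP^2$.
\end{enumerate}
\end{theorem}

\begin{lemma}\label{lem:pic}
Let $X$ be a Fano threefold over $\Z$ and let $p$ be a prime. Then $\rho(X_{\overline\F_p})=\rho(X_\CC)$, and Frobenius acts trivially on the rational N\'eron--Severi group of $X_{\overline\F_p}$.
\end{lemma}

\begin{proof}
For every prime $\ell$ we have $H^2(X_{\overline\Q},\Q_\ell(1))=\Pic(X_{\overline\Q})\otimes\Q_\ell$. By smooth proper base change, the finite Galois action on $\Pic(X_{\overline\Q})$ is unramified at every prime. It is therefore trivial, by Minkowski's theorem. For $\ell\neq p$, specialization shows that $H^2(X_{\overline\F_p},\Q_\ell(1))$ has dimension $\rho(X_\CC)$ and is spanned by Frobenius-invariant divisor classes.
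\end{proof}

\subsection{A criterion for a blow-up to be Fano}
Let $Y$ be a smooth projective threefold over $k$ and let $C\subset Y$ be a smooth curve. We say that a $\Q$-divisor $L$ on $Y$ \emph{bounds} $C$ if $L-E$ is nef on the blow-up of $Y$ along $C$, where $E$ is the exceptional divisor. The divisors which bound $C$ form a convex set.

\begin{lemma}\label{lem:bound}
\begin{enumerate}
\item[(a)] If $L$ is a divisor and $\mathcal I_C(L)$ is globally generated, then $L$ bounds $C$.
\item[(b)] If $C$ lies on a smooth surface $S\subset Y$, with $L-S$ nef on $Y$ and $L|_S-C$ nef on $S$, then $L$ bounds $C$.
\item[(c)] Let $C_1,\dots,C_r$ be disjoint smooth curves, bounded by $L_1,\dots,L_r$. If $-K_Y-\sum L_i$ is ample, then the blow-up $X$ of $Y$ along $\bigsqcup C_i$ is Fano.
\end{enumerate}
\end{lemma}

\begin{proof}
In case (a), $L-E$ is globally generated. In case (b), the strict transform $S'$ of $S$ is isomorphic to $S$, and $L-E=S'+(L-S)$. Hence $L-E$ is non-negative on the curves not contained in $S'$. Its restriction to $S'$ is $L|_S-C$, which is nef.

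For (c), write $-K_X=A+B$, with $A=-K_Y-\sum L_i$ and $B=\sum(L_i-E_i)$. The class $B$ is nef, and it is ample over $Y$. So $A+\varepsilon B$ is ample for small $\varepsilon>0$, and then so is $A+B$.
\end{proof}

\subsection{A criterion for the smoothness of Mukai's model}
Let $V$ be a $7$-dimensional vector space over $k$, and let $\omega_1,\omega_2,\omega_3$ be alternating forms on $V$, spanning a net $N$. They define a section of $(\Lambda^2\cU^\vee)^{\oplus3}$ on $\Gr(3,V)$. Denote its zero scheme by $X_N$. We call $N$ \emph{regular} if this section is transverse to the zero section. In that case $X_N$ is smooth of dimension $12-9=3$, and $-K_{X_N}=H$ by adjunction. For $k=\CC$ it is a prime Fano threefold of genus $12$, that is, a member of the family 1-10 (\cite{Muk92}).

Define a quadratic form on $V^{\oplus3}$ by
\[
q(u_1,u_2,u_3)=\omega_1(u_2,u_3)+\omega_2(u_3,u_1)+\omega_3(u_1,u_2).
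\]
Its matrix has the block shape familiar from the Toeplitz invariant of a net of quadrics.

\begin{proposition}\label{prop:criterion}
Suppose that every non-trivial linear combination of $\omega_1,\omega_2,\omega_3$ has rank $6$, and that the quadric $\{q=0\}\subset\PP^{20}$ is smooth. Then $N$ is regular.
\end{proposition}

\begin{proof}
The triple $(\omega_i)$ is an element of $\Lambda^2V^\vee\otimes k^3$, and $q$ is the quadratic map $V\otimes k^3\to\Lambda^3k^3$ which it induces. So the hypotheses do not depend on the basis of $N$.

Let $U\in X_N(k)$. The differential of the section at $U$ sends $\varphi\in\Hom(U,V/U)$ to the three forms
\[
u\wedge u'\longmapsto\omega_i(\varphi u,u')+\omega_i(u,\varphi u').
\]
Suppose that it is not surjective. Then its image is annihilated by a non-zero triple $(\xi_1,\xi_2,\xi_3)$ of elements of $\Lambda^2U$. After a change of basis of $N$, there is a basis $u_1,u_2,u_3$ of $U$ such that
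\[
\xi_1=\epsilon_1\,u_2\wedge u_3,\qquad\xi_2=\epsilon_2\,u_3\wedge u_1,\qquad\xi_3=\epsilon_3\,u_1\wedge u_2,
\]
where $\epsilon$ is $(1,1,1)$, $(1,1,0)$ or $(1,0,0)$. Thus, for all $v_1,v_2,v_3\in V$,
\begin{multline*}
\epsilon_1\big(\omega_1(v_2,u_3)+\omega_1(u_2,v_3)\big)+\epsilon_2\big(\omega_2(v_3,u_1)+\omega_2(u_3,v_1)\big)\\
+\epsilon_3\big(\omega_3(v_1,u_2)+\omega_3(u_1,v_2)\big)=0 .
\end{multline*}

In the first case, the differential of $q$ vanishes at $(u_1,u_2,u_3)$. So does $q$, because $U$ is isotropic. In the second case, $u_3$ lies in the kernels of $\omega_1$ and $\omega_2$, so $q$ and its differential vanish at $(0,0,u_3)$. Both contradict the smoothness of the quadric. In the third case, $u_2$ and $u_3$ lie in the kernel of $\omega_1$, which contradicts the hypothesis on ranks.
\end{proof}

We also need to know to what extent $X_N$ determines $N$. The following statement is weaker than Mukai's uniqueness theorem, and has a short proof.

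\begin{lemma}\label{lem:finiteorbits}
Let $k=\CC$ and let $X$ be a threefold. The regular nets $N$ with $X_N\simeq X$ form finitely many orbits under $\GL(V)$.
\end{lemma}

\begin{proof}
We first show that, for a regular net $N$,
\begin{enumerate}
\item[(i)] $H^1(X_N,\cU\otimes\cU^\vee)=0$;
\item[(ii)] $V^\vee\to H^0(X_N,\cU^\vee)$ is surjective;
\item[(iii)] $N$ is the kernel of $\Lambda^2V^\vee\to H^0(X_N,\Lambda^2\cU^\vee)$.
\end{enumerate}
Since $\Lambda^2\cU=\cU^\vee(-1)$, the $j$-th term $\mathcal K_j$ of the Koszul resolution of $\cO_{X_N}$ is a sum of Schur powers $S^{\lambda-(j,j,j)}\cU^\vee$, where $\lambda$ is a partition of $j$ inside a $3\times3$ square. By Bott's theorem, $S^\nu\cU^\vee$ can have cohomology only in the degrees $0,4,8,12$. Degree $4$ requires $\nu_2\geq-1$ and $\nu_3\leq-5$, and degree $8$ requires $\nu_1\geq-2$. Moreover $H^0(\mathcal K_1\otimes\Lambda^2\cU^\vee)$ has dimension $3$. Hence it suffices to prove that $H^4$ vanishes for
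\[
\mathcal K_3\otimes\cU\otimes\cU^\vee,\qquad\mathcal K_4\otimes\cU^\vee,\qquad\mathcal K_5\otimes\Lambda^2\cU^\vee,
\]
and that $H^8$ vanishes for the corresponding bundles with $\mathcal K_7,\mathcal K_8,\mathcal K_9$. The summands of the first two bundles have $\nu_3\geq-4$. Those of the third have $\nu_2\leq2-5+1=-2$. Those of the last three have $\nu_1\leq3-7+1=-3$. This proves (i)--(iii).

The morphisms $f\colon X\to\Gr(3,V)$ with $f^*H=-K_X$ form a scheme of finite type. In it, the locus where $f^*\cU$ is isomorphic to a given bundle without first-order deformations is open. By (i), the isomorphisms $f\colon X\to X_N$, for all regular $N$, therefore give finitely many bundles $f^*\cU$. By (ii), two of them which give the same bundle differ by an element of $\GL(V)$. By (iii), this element identifies the two nets.
\end{proof}

\section{The integral members of the deformation families}\label{sec:main}

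\subsection{Statement of the main result}
By the tables of \cite{MM81}, \cite{IP99} and \cite{ACC23}, there are $55$ families with $h^{1,2}=0$ and $\rho\leq6$. They are the $18$ toric families and the following $37$:
\begin{equation}\label{eq:list}
\begin{array}{l}
\text{1-10, 1-15, 1-16;}\\
\text{2-20, 2-21, 2-22, 2-24, 2-26, 2-27, 2-29, 2-30, 2-31, 2-32;}\\
\text{3-5, 3-8, 3-10, 3-12, 3-13, and 3-15 to 3-24;}\\
\text{4-3 to 4-8, 4-13;\quad 5-1;\quad 6-1.}
\end{array}
\end{equation}

\begin{theorem}\label{thm:main}
Let $\cF$ be a deformation family of complex Fano threefolds.
\begin{enumerate}
\item If $h^{1,2}\neq0$ or $\rho\geq7$, then $\cF(\Z)$ is empty.
\item If $\cF$ is one of {\rm 1-10, 2-20, 2-21, 2-22, 2-24, 3-5, 3-8, 3-10, 3-12, 4-13}, then $\cF(\Z)$ is infinite.
\item In the remaining $45$ cases, $\cF(\Z)$ is finite and non-empty. For the family {\rm 3-13} it has two elements.
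\end{enumerate}
\end{theorem}

The proof is completed at the end of Subsection \ref{ssec:obstr}.

\subsection{The threefolds of genus 12}\label{ssec:v22}
Let $\omega_1,\omega_2,\omega_3$ be the three forms of Theorem 1, in the order given there, and let $N_m$ be the net which they span.

\subsubsection{\textbf{The Pfaffians.}}
We have
\[
\omega:=x\omega_1+y\omega_2+z\omega_3=\sum_{i=0}^2a_i\wedge R_i+z\,b_1\wedge b_2+mz\,a_1\wedge a_2,
\]
where
\[
R_0=xb_0+yb_1+zb_3,\qquad R_1=zb_0+xb_1+yb_2,\qquad R_2=zb_0+xb_2+yb_3 .
\]
The seven principal $6\times6$ Pfaffians of $\omega$ are the coefficients of its third divided power. Omitting the signs $\wedge$, this power is
\[
-a_0a_1a_2\big(R_0R_1R_2-mz^2\,b_1b_2R_0\big)-z\sum_{i<j}a_ia_j\,b_1b_2R_iR_j .
\]
So, up to sign, the Pfaffians are
\begin{equation}\label{eq:pfaff}
\begin{gathered}
z^3,\qquad xyz-z^3,\qquad yz^2,\\
P_1=x^3-xyz+y^2z-mxz^2,\qquad P_2=x^2y-y^2z-xz^2,\\
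P_3=xy^2+xz^2-yz^2,\qquad P_4=y^3+x^2z-mz^3 .
\end{gathered}
\end{equation}

\subsubsection{\textbf{Smoothness.}}

\begin{proposition}\label{prop:v22smooth}
For every $m$, the scheme $X_m$ is a Fano threefold over $\Z$. Its complex fibre lies in the family {\rm 1-10}.
\end{proposition}

\begin{proof}
We check the hypotheses of Proposition \ref{prop:criterion} over an arbitrary $k$. At a common zero of the cubics \eqref{eq:pfaff} we have $z=0$, and then $P_1$ and $P_4$ give $x=y=0$. So the net has constant rank $6$.

The form $q$ is linear in $u_3$, with coefficient
\[
\lambda(u_1,u_2)=\omega_1(u_2,\cdot)-\omega_2(u_1,\cdot)\in V^\vee .
\]
The map $\lambda\colon V^{\oplus2}\to V^\vee$ is surjective. In the coordinates $(a;b)$, its kernel consists of the pairs
\[
u_1=(r_0,r_1,0;\,s_0,s_1,s_2,s_3),\qquad u_2=(0,r_0,r_1;\,s_1,s_2,s_3,s_4).
\]
Hence $q$ is the orthogonal sum of seven hyperbolic planes and of the restriction of $\omega_3(u_1,u_2)$ to this kernel. The restriction is
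\[
s_1s_3-s_2^2+r_0(s_4-s_0)+r_1(s_1-s_0+mr_1).
\]
Thus $q$ is the sum of ten hyperbolic planes and of $-s_2^2$. It defines a smooth quadric in every characteristic, including $2$.

The section defining $X_m$ is therefore transverse on every geometric fibre of $\Gr(3,7)_\Z$. So $X_m$ is smooth over $\Z$, and $-K_{X_m}=H$ is ample.
\end{proof}

By Lemma \ref{lem:pic}, all the geometric fibres of $X_m$ have Picard rank one.

\subsubsection{\textbf{Variation of moduli.}}

\begin{proposition}\label{prop:v22moduli}
A complex threefold is isomorphic to $(X_m)_\CC$ for at most finitely many $m$.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:finiteorbits}, it suffices to show that each $\GL_7(\CC)$-orbit contains $N_m$ for only finitely many $m$.

Let $\phi$ be a linear form on the quartics in $x,y,z$ which vanishes on the multiples of the cubics \eqref{eq:pfaff}. It kills the monomials divisible by $z^3$, $xyz$ or $yz^2$. Modulo these, the multiples of $P_1,\dots,P_4$ span the same space as
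\[
x^3z,\quad xy^3,\quad y^4,\quad y^3z+x^2z^2,\quad x^3y-x^2z^2,\quad x^2y^2+x^2z^2,\quad x^4-mx^2z^2 .
\]
So $\phi$ is unique up to a scalar. With $\phi(x^2z^2)=1$, we get
\[
\phi\big((Ax+By+Cz)^4\big)=mA^4+4A^3B-6A^2B^2+6A^2C^2-4B^3C .
\]
The plane quartic with this equation depends, up to projective equivalence, only on the orbit of $N_m$.

The equation is quadratic in $C$, with discriminant
\[
8\,(2B^6+18A^4B^2-12A^5B-3mA^6).
\]
So the quartic is birational to the curve
\begin{equation}\label{eq:genus2}
w^2=2t^6+18t^2-12t-3m .
\end{equation}
The derivative $12(t^5+3t-1)$ of the right-hand side has simple roots. Hence, for every complex value of $m$, the roots of the sextic have multiplicity at most two, and the sextic is stable. We obtain a morphism from the $m$-line to the GIT quotient of the space of binary sextics. It is not constant, because the discriminant vanishes for some but not all $m\in\CC$. Thus \eqref{eq:genus2} has genus two for all but finitely many $m$, and each curve of genus two occurs for at most finitely many $m$.
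\end{proof}

This proves Theorem 1.

\subsection{Construction of integral members}\label{ssec:constr}

\begin{proposition}\label{prop:exist}
If $h^{1,2}=0$ and $\rho\leq6$, then $\cF(\Z)$ is non-empty.
\end{proposition}

The proof occupies this subsection. We realize over $\Z$ the descriptions in the tables of \cite{MM81}, with a parameter whenever one will be needed later.

\subsubsection{\textbf{Toric threefolds, products and divisors.}}\label{par:easy}
The fan of a smooth toric Fano threefold defines a Fano threefold over $\Z$. The four points of the standard frame of $\PP^2_\Z$ are in general position modulo every prime; blowing them up and multiplying by $\PP^1$ gives 6-1. The quadric
\[
Q=\{x_0x_1+x_2x_3+x_4^2=0\}\subset\PP^4
\]
and the flag threefold $W$ give 1-16 and 2-32. The families 3-17 and 2-24 contain the divisors
\begin{gather}
\{z_0x_0y_0+z_1x_1y_1+z_2(x_0y_1+x_1y_0)=0\}\subset\PP^1\times\PP^1\times\PP^2,\notag\\
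\{u(a^2+b^2-mc^2)+v(ab-c^2)+w\,ac=0\}\subset\PP^2\times\PP^2.\label{eq:224}
\end{gather}
In both cases the coefficients of $z_0,z_1,z_2$, resp.\ of $u,v,w$, have no common zero over any field. So these divisors are $\PP^1$-bundles and are smooth over $\Z$. They are Fano by adjunction.

\subsubsection{\textbf{The quintic del Pezzo threefold and its twisted cubics.}}\label{par:v5}
Let $a_0,a_1,b_0,b_1,b_2$ be the coordinates on $\Z^5$, and write $b_{ij}=b_i\wedge b_j$. Let $C_3\subset\Gr(2,5)$ be the curve of the planes spanned by $(s,t,0,0,0)$ and $(0,0,s^2,st,t^2)$. Its linear span is the $\PP^3$ of $2\times3$ Hankel matrices, on which the Pl\"ucker equations restrict to the $2\times2$ minors. So $C_3$ is a twisted cubic, cut out on $\Gr(2,5)$ by linear forms. The forms
\[
\eta_1=a_0\wedge b_1-a_1\wedge b_0,\qquad\eta_2=a_0\wedge b_2-a_1\wedge b_1,\qquad\eta_3=a_0\wedge a_1-b_{02},
\]
together with $b_{01},b_{02},b_{12}$, are a basis of the module $K$ of linear forms vanishing on $C_3$.

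For $u,v\in\Z$, let $Y_{u,v}\subset\Gr(2,5)$ be the linear section defined by the net
\[
M_{u,v}=\langle\eta_1+ub_{01},\ \eta_2+vb_{01},\ \eta_3\rangle\subset K .
\]
The combination with coefficients $x,y,z$ has, among its $4\times4$ Pfaffians and up to sign,
\[
y^2,\qquad z^2+xy,\qquad x^2-z(ux+vy).
\]
So over any $k$ all non-trivial combinations have rank $4$. A hyperplane is tangent to $\Gr(2,5)$ at $U$ only if the corresponding form has $U$ in its kernel. Hence $Y_{u,v}$ is smooth over $\Z$, with $-K=2H$. It belongs to 1-15 and contains $C_3$.

\subsubsection{\textbf{Curves on quadrics.}}
The quadric $Q$ contains the conic and the lines
\begin{gather*}
\Gamma=\{x_2=x_3=0\},\qquad\ell_1=\{x_0=x_2=x_4=0\},\\
\ell_2=\{x_1=x_3=x_4=0\},\qquad\ell_3=\{x_0-x_2=x_1+x_3=x_4=0\}.
\end{gather*}
We have $\ell_1\cap\ell_2=\Gamma\cap\ell_3=\varnothing$ over $\Z$.

Let $Q'_m\subset\PP^4$ be defined by
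\begin{align*}
q'_m&=(x_1x_2-x_0x_3)+(x_2x_3-x_1x_4)+(m+1)(x_1x_3-x_2^2)+m(x_2x_4-x_3^2)\\
&=x_3\big(-x_0+(m+1)x_1+x_2-mx_3\big)-(x_1-mx_2)(x_4-x_2)-x_2^2 .
\end{align*}
The first expression shows that $Q'_m$ contains the rational normal quartic $C_4$ given by $x_i=s^{4-i}t^i$. The second shows that $Q'_m\simeq Q$ over $\Z$.

Put $\beta=m^2+m$ and $\gamma=m^2-m$, and let $Q''_m\subset\PP^4$ be defined by
\begin{align*}
q''_m&=z^2+x_0x_1+y_0y_1+x_0y_0+x_1y_0+\beta x_1y_1+\gamma x_0y_1\\
&=z^2+(x_0+y_0+\beta y_1)(x_1+y_0+\gamma y_1)-(y_0+m^2y_1)\big(y_0+(m^2-1)y_1\big).
\end{align*}
Again $Q''_m\simeq Q$ over $\Z$. The planes $y_0=y_1=0$ and $x_0=x_1=0$ cut out two disjoint smooth conics $\Gamma_1$ and $\Gamma_2$ on it.

\subsubsection{\textbf{Graphs of maps of the line.}}
Consider the following endomorphisms of $\PP^1_\Z$, where $f_d$ has degree $d$ on every fibre:
\[
f_0=0,\quad f_1=t,\quad f_2=t^2,\quad f_3=t+\frac1{t^2+mt},\quad f_4=t^4+t^2+mt,\quad f_5=t^5+t^2+mt .
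\]
For $f_3$, note that $t^3+mt^2s+s^3$ and $st(t+ms)$ have no common zero on $\PP^1_\Z$. The graph $G_d\subset\PP^1\times\PP^1$ of $f_d$ is smooth over $\Z$. Its equation has degree $1$ in the target variable and degree $d$ in the source variable. We denote by $\nu_1,\nu_2\colon\PP^1\to\PP^2$ the standard embeddings as a line and as a conic.

\subsubsection{\textbf{Blow-ups along curves.}}
Each row of Table \ref{table} gives a smooth projective scheme $Y$ over $\Z$ and one or two disjoint curves in it, smooth over $\Z$. The blow-up is then smooth and projective over $\Z$, and its formation commutes with passage to the fibres.

On each geometric fibre, the divisors $L_i$ bound the curves. This follows from Lemma \ref{lem:bound}(b) when a surface $S$ is indicated, and from Lemma \ref{lem:bound}(a) otherwise. In every row $-K_Y-\sum L_i$ is ample. So the blow-up is a Fano threefold over $\Z$, by Lemma \ref{lem:bound}(c).

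\begin{table}[ht]
\centering\small
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{l|l|l|l|l}
Family & $Y$ & Centre & $L_i$ & $S$\\ \hline
2-22 & $\PP^3$ & $G_3\subset S$ & $3H$ & Segre quadric\\
2-27; 2-30 & $\PP^3$ & twisted cubic; conic & $2H$ &\\
3-12 & $\PP^3$ & twisted cubic $\sqcup$ line & $2H,\ H$ &\\
3-18 & $\PP^3$ & conic $\sqcup$ line & $2H,\ H$ &\\
3-16; 3-23 & $V_7$ & twisted cubic; conic & $2H-E_0$ &\\
2-20 & $Y_{u,v}$ & $C_3$ & $H$ &\\
2-21 & $Q'_m$ & $C_4$ & $2H$ &\\
3-10 & $Q''_m$ & $\Gamma_1\sqcup\Gamma_2$ & $H,\ H$ &\\
2-26 & $Q$ & $G_2\subset S$ & $2H$ & $\{x_4=0\}$\\
2-29; 2-31 & $Q$ & $\Gamma$;\ \ $\ell_1$ & $H$ &\\
3-15; 3-20 & $Q$ & $\Gamma\sqcup\ell_3$;\ \ $\ell_1\sqcup\ell_2$ & $H,\ H$ &\\
3-24 & $W$ & $\Phi_1$ & $H_1$ &\\
4-7 & $W$ & $\Phi_1\sqcup\Phi_2$ & $H_1,\ H_2$ &\\
3-22; 3-8; 3-5 & $\PP^1\times\PP^2$ & $(f_d,\nu_2)$, $d=0;4;5$ & $H_1+\frac52H_2$ & $\PP^1\times\nu_2(\PP^1)$\\
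3-21 & $\PP^1\times\PP^2$ & $(f_2,\nu_1)$ & $H_1+2H_2$ & $\PP^1\times\nu_1(\PP^1)$\\
4-5 & $\PP^1\times\Sigma$ & $(f_2,\nu_1)$ & $H_1+\frac32H_2+\frac12F$ & $\PP^1\times\nu_1(\PP^1)$\\
4-8; 4-6; 4-3; 4-13 & $(\PP^1)^3$ & $(t,t,f_d)$, $d=0;1;2;3$ & $\frac32H_1+\frac32H_2+H_3$ & diagonal $\times\,\PP^1$
\end{tabular}
\medskip
\caption{Twenty-seven families obtained by blowing up curves.}\label{table}
\end{table}

Some entries need an explanation.
\begin{itemize}
\item For 3-12, view the numerator and the denominator of $f_3$ as linear forms on the $\PP^3$ spanned by the twisted cubic. The line is their zero locus.
\item For 3-18, take the conic $\{x_3=x_0x_1-x_2^2=0\}$ and the line $\{x_0=x_1=0\}$.
\item $V_7$ is the blow-up of $\PP^3$ at a $\Z$-point of the given curve, $E_0$ is its exceptional divisor, and the centre is the strict transform of the curve. Here $-K_{V_7}=2(2H-E_0)$.
\item $\Phi_i$ is the fibre of the $i$-th projection of $W$ over $(1:0:0)$.
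\item $\Sigma$ is the blow-up of $\PP^2$ at a $\Z$-point disjoint from $\nu_1(\PP^1)$, $H_2$ is the class of a line, and $F$ is the class of a ruling. Here $-K_Y=2H_1+2H_2+F$.
\end{itemize}

\subsubsection{\textbf{Points on a conic.}}
Choose three disjoint sections $p_1,p_2,p_3$ of $\Gamma\simeq\PP^1_\Z$. For $r=2,3$, let $Q_r$ be the blow-up of $Q$ at $p_1,\dots,p_r$, with exceptional divisors $E_i$. Work on a geometric fibre. The line through $p_i$ and $p_j$ meets $Q$ exactly in these two points. So the classes $H$, $H-E_i$ and $H-E_i-E_j$ are nef.

A positive combination of nef classes which span $\Pic(Q_r)_\Q$ is ample. Hence
\[
-K_{Q_2}=(H-E_1)+(H-E_2)+(H-E_1-E_2)
\]
is ample, and $Q_2$ gives 3-19. The class $2H-\sum E_i$ is also ample on $Q_r$. For $r=2$ it is half the sum of the four nef classes above. For $r=3$ it is a third of the sum of the six classes $H-E_i$ and $H-E_i-E_j$.

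By Lemma \ref{lem:bound}(a), $L=H-\sum E_i$ bounds the strict transform of $\Gamma$. Since $-K_{Q_r}-L=2H-\sum E_i$, the blow-up along this curve is a Fano threefold over $\Z$. For $r=2$ it belongs to 4-4. For $r=3$ it has $\rho=5$ and $(-K)^3=28$, so it belongs to 5-1.

\subsubsection{\textbf{The family 3-13.}}\label{par:313}
For a $3\times3$ matrix $M$, let $\delta(M)$ be the half-discriminant of the quadratic form $x\cdot Mx$, normalized by $\delta(I)=4$. It is invertible exactly when the conic $x\cdot Mx=0$ is smooth. If $\det M$ and $\delta(M)$ are invertible, put
\[
C_M=\{(x,Mx)\ :\ x\cdot Mx=0\}\subset W .
\]
The matrices
\begin{equation}\label{eq:M}
M_\epsilon=\begin{pmatrix}0&\epsilon&1\\-\epsilon&-1&1\\0&-1&0\end{pmatrix},\qquad\epsilon=\pm1,
\end{equation}
have $x\cdot M_\epsilon x=x_0x_2-x_1^2$, $\delta(M_\epsilon)=1$ and $\det M_\epsilon=\epsilon$. So they define smooth curves over $\Z$.

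On a geometric fibre, let $S\in|2H_1|$ be the preimage of the conic under the first projection. It is a ruled surface with $-K_S=2H_2$, and $C_M$ is a section with $C_M^2=2$. The class $(2H_1+H_2)|_S-C_M$ has degree $0$ on the rulings and degree $4$ on $C_M$, so it is nef. By Lemma \ref{lem:bound}(b), $2H_1+H_2$ bounds $C_M$. By symmetry and convexity, so does $\frac32(H_1+H_2)$. Since $-K_W=2H_1+2H_2$, the blow-up of $W$ along $C_{M_\epsilon}$ is a Fano threefold over $\Z$. It belongs to 3-13.

Together with Proposition \ref{prop:v22smooth}, this covers the toric families and the whole list \eqref{eq:list}. Proposition \ref{prop:exist} is proved.

\subsection{Infinitely many members in higher Picard rank}\label{ssec:infinite}

\begin{proposition}\label{prop:infinite}
The set $\cF(\Z)$ is infinite for the families {\rm 2-20, 2-21, 2-22, 2-24, 3-5, 3-8, 3-10, 3-12} and {\rm 4-13}.
\end{proposition}

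\begin{proof}
We work over $\CC$. The Mori cone of a Fano threefold is polyhedral, so the threefold has finitely many contractions. For the blow-ups of Table \ref{table}, it therefore suffices to show that the pairs formed by $Y$ and the centre fall into infinitely many isomorphism classes.

\smallskip
\emph{The families 2-22, 3-12 and 4-13.} The pair determines $f_3$ up to automorphisms of the source and the target. For 2-22 one uses a ruling of the unique quadric containing the centre, for 3-12 the projection from the line, and for 4-13 the projection of degree $3$. Put $w=t+m/2$ and $c=m^2/4$. For $m\neq0$, the critical points of $f_3$ are the roots of
\[
w^4-2cw^2-2w+c^2 .
\]
The classical invariants of this quartic are $I=16c^2$ and $J=-128c^3-108$. The ratio $J^2/I^3$ takes infinitely many values.

\smallskip
\emph{The families 3-8 and 3-5.} The pair determines $f_d$ in the same sense, with $d=4$ or $5$. The only totally ramified point of $f_d$ is $\infty$. The other critical points are the roots of $dt^{d-1}+2t+m$, and their sum is $0$. So an equivalence between two of these maps acts on the source by $t\mapsto\zeta t$, with $\zeta^{d-2}=1$. It preserves $|m|$.

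\smallskip
\emph{The family 2-21.} An isomorphism of pairs is induced by an element of $\SL_2$, acting on $\PP^4$ through its action on $C_4$. This action preserves $x_0x_4-4x_1x_3+3x_2^2$, and hence the dual operator
\[
\Delta=4\partial_0\partial_4-\partial_1\partial_3+\tfrac13\partial_2^2 .
\]
So $(\Delta q'_m)^5/\operatorname{disc}(q'_m)$ is an invariant of the pair. The discriminant does not depend on $m$, while $\Delta q'_m=-\frac53(m+1)$.

\smallskip
\emph{The family 3-10.} The two conics span two subspaces of $\CC^5$ which meet in the $z$-axis. The orthogonal complements of this axis in them are the $x$-plane and the $y$-plane. Project orthogonally from the first to the second and back. The trace of the resulting endomorphism is an invariant of the pair, and it equals $2(\beta+\gamma)=4m^2$.

\smallskip
\emph{The family 2-20.} The embedding $Y_{u,v}\subset\Gr(2,5)$ is intrinsic: $\CC^5$ is the space of quadrics containing $Y_{u,v}\subset\PP^6$, and a point corresponds to the pencil of those which are singular at it. So an isomorphism of pairs is induced by the stabilizer $G\subset\PGL_5$ of $C_3$. On $C_3$ we have $\cU^\vee\simeq\cO(1)\oplus\cO(2)$, and the five coordinates form a basis of its sections. This bundle has a $4$-dimensional group of automorphisms. Hence $\dim G\leq3+4-1=6$.

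Consider the morphism
\[
G\times\A^2\longrightarrow\Gr(3,K),\qquad(g,u,v)\longmapsto g\,M_{u,v}.
\]
A tangent vector at $M_{0,0}$ is given by the images of $\eta_1,\eta_2,\eta_3$ in $K/M_{0,0}=\langle b_{01},b_{02},b_{12}\rangle$. The substitutions $a_i\mapsto a_i+\varepsilon b_i$ and $a_i\mapsto a_i+\varepsilon b_{i+1}$ preserve $C_3$ and give the vectors
\[
(2b_{01},\,b_{02},\,0),\qquad(b_{02},\,2b_{12},\,0).
\]
The rescaling of $(a_0,a_1)$ and the two root subgroups of $\SL_2$ give non-zero multiples of
\[
(0,0,b_{02}),\qquad(0,0,b_{01}),\qquad(0,0,b_{12}).
\]
The parameters $u$ and $v$ give $(b_{01},0,0)$ and $(0,b_{01},0)$. These seven vectors are independent, so the image of the morphism has dimension at least $7>\dim G$. As $\Z^2$ is Zariski dense in $\A^2$, the nets $M_{u,v}$ with $u,v\in\Z$ do not lie in finitely many $G$-orbits.

\smallskip
\emph{The family 2-24.} The projection of \eqref{eq:224} to the plane with coordinates $u,v,w$ is a conic bundle. Its discriminant is the cubic
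\[
uw^2=(v+mu)(v^2-4u^2),
\]
wh whose $j$-invariant is a non-constant rational function of $m$.
\end{proof}

\subsection{Obstructions and proof of the main theorem}\label{ssec:obstr}

\subsubsection{\textbf{Large Picard rank.}}
The following is the usual argument for del Pezzo surfaces, combined with Tanaka's theorem.

\begin{proposition}\label{prop:rho7}
A Fano threefold $X$ over $\Z$ has $\rho(X_\CC)\leq6$.
\end{proposition}

\begin{proof}
Suppose not. By Lemma \ref{lem:pic} and Theorem \ref{thm:tanaka}, $X_{\overline\F_2}\simeq\PP^1\times S$, where $S$ is a del Pezzo surface of degree at most $4$, and Frobenius acts trivially on the Picard group. So the contraction to $S$ descends to $\F_2$, and so does every $(-1)$-curve of $S$. Every form of $\PP^2$ over a finite field is trivial. Thus $S$ is the blow-up of at least five points of $\PP^2(\F_2)$, no three of them collinear. But only three $\F_2$-rational lines pass through one of these points, and each contains at most one of the others. This is a contradiction.
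\end{proof}

\subsubsection{\textbf{A unit on the family 3-13.}}
Over an algebraically closed field, a curve as in Theorem \ref{thm:tanaka}(2) is a copy of $\PP^1$, and both projections are given by bases of $H^0(\cO(2))$. So the curve is $\{(x,Mx)\}$, with $M$ invertible and $x$ running through a smooth conic. The form $x\cdot Mx$ vanishes on this conic. It is not zero, since an alternating $3\times3$ matrix is singular. Hence $\delta(M)\neq0$, and the curve is the curve $C_M$ of \ref{par:313}.

\begin{lemma}\label{lem:j}
Suppose that $k$ has characteristic $0$, and let $X$ be the blow-up of $W$ along $C_M$. Then $\iota(X):=\delta(M)/\det M$ depends only on the isomorphism class of $X$. If $\iota(X)\neq4$, it determines this class.
\end{lemma}

\begin{proof}
The ratio is unchanged by $M\mapsto c\,{}^tAMA$. It is also unchanged by $M\mapsto M^{-1}$, which corresponds to exchanging the factors of $W$, because $\delta(M^{-1})=\delta(M)/(\det M)^2$. So it is an invariant of the pair $(W,C_M)$. Next,
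\[
X\simeq\{x\cdot y=y\cdot z=z\cdot Mx=0\}\subset\PP^2\times\PP^2\times\PP^2 .
\]
The projections to $(x,z)$ and to $(z,y)$ are again blow-ups of flag threefolds. In the coordinates $(x,{}^tMz)$, resp.\ $(z,y)$, the centre is $C_{{}^tM}$. Since $\rho(X)=3$, the nef cone is spanned by the three hyperplane classes, and these three projections are all the extremal contractions. They give the same ratio, which proves the first assertion.

Finally, we may assume that $M=I+A_v$, where $A_v$ is the skew matrix of the cross product with a vector $v$. Then $\iota(X)=4/(1+v\cdot v)$. The group $\mathrm{SO}_3(k)$ acts transitively on the vectors of any given non-zero norm.
\end{proof}

\begin{proposition}\label{prop:313}
For the family {\rm 3-13}, the set $\cF(\Z)$ consists of the two threefolds with $\iota=\pm1$.
\end{proposition}

\begin{proof}
Both values occur, by \eqref{eq:M}. Conversely, let $X$ be a Fano threefold over $\Z$ with $X_\CC$ in the family 3-13. By Lemma \ref{lem:j}, $\iota(X_\CC)$ is fixed by all automorphisms of $\CC$, so it is rational. We show that it is a unit at every prime $p$.

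Let $k=\overline\F_p$, and let $R$ be the ring of Witt vectors of $k$. By Lemma \ref{lem:pic} and Theorem \ref{thm:tanaka}, $X_k$ is the blow-up of $W_k$ along a curve $C_{\overline M}$. In particular, $\cO$, $H_1$, $H_2$ and $H_1+H_2$ have no higher cohomology on $X_k$, and their spaces of sections have dimensions $1,3,3,8$. So these line bundles and their sections lift to $X_R$. The same holds for the bilinear relation between the sections of $H_1$ and $H_2$. We obtain a morphism $g\colon X_R\to W_R$ which lifts the blow-up.

Let $E$ be the zero scheme of the Jacobian determinant of $g$. Its special fibre is the exceptional divisor, which is a ruled surface over $C_{\overline M}\simeq\PP^1$. Hence $E$ is smooth over $R$. The pull-backs to $E_k$ of $\cO_{\PP^1}(i)$, for $i\geq0$, have no higher cohomology. So the ruling lifts to a morphism $E\to\PP^1_R$. For the same reason, $H_1|_E$ and $H_2|_E$ are pulled back from $\cO_{\PP^1}(2)$, together with all their sections. Therefore $g|_E$ factors through a morphism $\PP^1_R\to W_R$ which lifts $C_{\overline M}$. Its image is $C_M$, for a matrix $M$ over $R$ which lifts $\overline M$.

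On the geometric generic fibre, $g$ has degree one, because $(H_1+H_2)^3$ is constant in the family. It has relative Picard rank one, and it contracts $E$ onto $C_M$. By Mori's classification of extremal contractions (\cite{Mor82}), it is the blow-up of this curve. So $\iota(X_\CC)=\delta(M)/\det M$ lies in $R^\times$.
\end{proof}

\subsubsection{\textbf{End of the proof.}}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Assertion (1) follows from Theorem \ref{thm:AF} and Proposition \ref{prop:rho7}. Assertion (2) follows from Propositions \ref{prop:v22smooth}, \ref{prop:v22moduli} and \ref{prop:infinite}. In (3), the sets are non-empty by Proposition \ref{prop:exist}, and the family 3-13 is treated in Proposition \ref{prop:313}. Each of the other $44$ families has only finitely many smooth complex members; see \cite{CPS19} and \cite{ACC23}.
\end{proof}

\section{Consequences for finiteness and for good reduction}\label{sec:cons}

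\subsection{Other base rings and other dimensions}
Recall that a Fano threefold is \emph{prime} if its canonical class generates its geometric Picard group.

\begin{corollary}
Let $F$ be a number field and let $T$ be a finite set of finite places of $F$, possibly empty.
\begin{enumerate}
\item There are infinitely many prime Fano threefolds over $F$ which have a Fano model over $\cO_{F,T}$ and are pairwise non-isomorphic over $\overline F$.
\item For every $n\geq3$, there are infinitely many Fano varieties of dimension $n$ with the same two properties.
\end{enumerate}
\end{corollary}

\begin{proof}
For (1), take the base changes of the $X_m$. For (2), take those of $X_m\times\PP^{n-3}$. A complex Fano variety has finitely many contractions, so by Proposition \ref{prop:v22moduli} it is isomorphic to only finitely many of these products.
\end{proof}

By \cite{Sch85}, the bound $n\geq3$ is optimal.

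\begin{remark}
The proof of Proposition \ref{prop:v22smooth} applies with $m$ an indeterminate. So there is a smooth family of prime Fano threefolds over the whole of $\A^1_\Z$, whose complex fibres have non-constant moduli. The curves \eqref{eq:genus2}, which detect the variation, acquire singularities while the threefolds stay smooth. For this reason Faltings' theorem places no restriction on the $X_m$.
\end{remark}

\subsection{Smooth models which need not be Fano}
If ampleness is required only on the generic fibre, the theorem of Abrashkin and Fontaine is the only obstruction.

\begin{corollary}
A deformation family of complex Fano threefolds contains the complex fibre of a smooth projective scheme over $\Z$ if and only if its members have $h^{1,2}=0$.
\end{corollary}

\begin{proof}
The condition is necessary by Theorem \ref{thm:AF}. It is sufficient for $\rho\leq6$ by Proposition \ref{prop:exist}. For $\rho\geq7$, choose $\rho-2$ points of $\PP^2(\Q)$ in general position and blow them up one after the other, starting from $\PP^2_\Z$. At each step the next point extends to a section, by properness. So the result $S$ is smooth and projective over $\Z$, and $\PP^1\times S$ has the required complex fibre.
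\end{proof}

\end{document}
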